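# Primal-Dual Decomposition in $\widetilde{\mathcal O}(\sqrt n)$ Passes over the Sharp Operators

Claude

*Autonomous unpublished manuscript*

## Abstract

We study convex programs with $N$ blocks coupled by $n$ linear constraints, where each block is accessible only through its Fenchel-type (sharp) operator. Universal primal-dual methods solve such problems with a number of passes over the blocks that is polynomial in $1/\epsilon$. Cutting-plane methods need $\mathcal O(nL)$ passes, where $L=\log(nN/\epsilon)$. We give a randomized method that returns a primal $\epsilon$-solution after $\mathcal O(N\sqrt n\,L^2)+(nL)^{\mathcal O(1)}$ block calls. It needs no smoothness, strong convexity, proximal operator or barrier for any block. We also prove that every randomized method needs $\Omega(N\sqrt{n/\log N})$ calls, even for strongly convex blocks. The oracle complexity is therefore $N\sqrt n$, up to logarithmic factors, once $N$ exceeds a fixed polynomial in $nL$. Both bounds also hold for minimizing a sum of $N$ black-box convex functions on $\mathbb R^n$.

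## 1 Introduction

This paper concerns the separable constrained template

$$
f^\star:=\min_{x_i\in\mathcal X_i}\Big\{f(x):=\sum_{i=1}^N f_i(x_i)\ :\ \sum_{i=1}^N A_ix_i-b\in\mathcal K\Big\},\tag{1}
$$

where the $f_i$ and $\mathcal X_i$ are convex and $\mathcal K\subseteq\mathbb R^n$ is a known closed convex set. Block $i$ is available through its *sharp operator*, which maps a price $\lambda\in\mathbb R^n$ to

$$
x_i^*(\lambda)\in\arg\max_{x\in\mathcal X_i}\{-\langle\lambda,A_ix\rangle-f_i(x)\}.\tag{2}
$$

This is the access model of Lagrangian and Dantzig–Wolfe decomposition [2]. A call to (2) may be an eigenvector computation or a combinatorial subproblem, so we count these calls. We refer to $N$ calls as a *pass*.

Yurtsever, Tran-Dinh and Cevher [1] showed that sharp operators can replace proximal operators in primal-dual methods. Their accelerated method takes $\mathcal O(\epsilon^{-2/(1+3\nu)})$ passes when the dual gradient is Hölder continuous of order $\nu$. At high accuracy, cutting planes with accuracy certificates take $\mathcal O(nL)$ passes [4, 5]. These rates are essentially optimal when the dual function is a single black box [3]. They leave open what can be gained by calling the blocks individually.

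The known gains need moderate conditioning or additional structure. Finite-sum methods have a polynomial dependence on the accuracy or the condition number [6]. The method of [7] exploits blocks that involve few dual coordinates, and its bound is $\widetilde{\mathcal O}(Nn)$ under dense coupling. Clarkson's algorithm [8] makes $\mathcal O(Nn)$ violation tests on $N$ constraints. Square-root iteration counts are known for explicit linear programs [9] and for blocks equipped with self-concordant barriers [10]. Sums of norms can be sparsified outright [11]. For general blocks at high accuracy, we know of no bound whose leading term improves on $Nn$.

We show that the correct leading term is $N\sqrt n$:

$$
\Omega\Big(N\sqrt{n/\log N}\Big)\ \le\ \text{number of block calls}\ \le\ \mathcal O\big(N\sqrt n\,L^2\big)+(nL)^{\mathcal O(1)}.
$$

The upper bound (Theorems 4.1 and 4.2) makes no smoothness assumption. The lower bound (Theorem 5.1) holds at accuracy of order $1/n$ and with Lipschitz dual gradients. The exponent of the additive polynomial is large and we have not optimized it, so the bounds meet only in the many-block regime.

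The method builds a convex body from a small random sample of the blocks and follows a central path for the entropic barrier of that body. Its key property is that $\mathcal O(\log N)$ random prices suffice to certify, for almost every block, that the block is nearly affine on an *entire* Dikin ellipsoid. A proximal Newton step then costs $\mathcal O(\log N)$ passes.

Several ingredients come from earlier work. The sampling of constraints is Clarkson's [8]. The entropic barrier is due to Bubeck and Eldan [12], and its implementation by sampling goes back to [14, 15]. Proximal path-following was developed in [16]. Spending one pass per local ball, and hiding a chain among $N$ components, both appear in [17] for dimension-free minimax problems. Our lower bound also uses a variant of the wall function of [18].

**Paper organization:** Section 2 sets up the dual problem. Section 3 constructs local models of the dual function. Section 4 presents the algorithms and their guarantees, and Section 5 the lower bound. The proofs are in the supplementary material.

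**Notation and terminology:** We take $n,N\ge2$ and $0<\epsilon\le1$, and put $L:=\lceil\log(nN/\epsilon)\rceil$. We write $\|\cdot\|$ for the Euclidean norm, $\mathbb B$ for its unit ball, $\|u\|_M^2:=u^TMu$, and $Ax:=\sum_iA_ix_i$. The symbol $\mathrm{poly}$ denotes a quantity bounded by a fixed power of $nL$. All implicit constants are absolute.

**Definition 1.1.** A point $x\in\prod_i\mathcal X_i$ is an *$\epsilon$-solution* of (1) if $f(x)\le f^\star+\epsilon$ and $\mathrm{dist}(Ax-b,\mathcal K)\le\epsilon$.

If (1) has a Lagrange multiplier of norm at most $\Lambda$, such a point also satisfies $f(x)\ge f^\star-\Lambda\epsilon$.

## 2 Primal-dual preliminaries

**Fundamental assumptions:** We use the following normalization. Other bounds on the data only change the argument of the logarithm in $L$.

**Assumption A.1.** Problem (1) is feasible. Each $\mathcal X_i$ is compact and convex, each $f_i$ is closed and convex, and $\|A_ix\|\le1$ and $|f_i(x)|\le1$ on $\mathcal X_i$. A call to block $i$ returns $x_i^*(\lambda)$ and $f_i(x_i^*(\lambda))$, with ties in (2) broken by an arbitrary fixed rule.

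The constraint can be reduced to $Ax=0$. To do so, add a known slack block with zero cost, matrix $-I$ and domain $(b+\mathcal K)\cap N\mathbb B$, and divide all matrices by $N$. We use this form from now on.

**The dual problem:** Let $g_i(\lambda)$ be the optimal value in (2). It is convex and $1$-Lipschitz, and weak duality reads $\sum_ig_i\ge-f^\star$. A call at $y$ reveals the *cut*

$$
c_{i,y}(\lambda):=-\langle\lambda,A_ix_i^*(y)\rangle-f_i(x_i^*(y)),
$$

an affine minorant of $g_i$ that is tight at $y$. We therefore first study

$$
G^\star:=\min_{\lambda\in\mathbb B}\Big\{G(\lambda):=\sum_{i=1}^Ng_i(\lambda)\Big\}.\tag{3}
$$

In (3), the $g_i$ are arbitrary convex $1$-Lipschitz functions on $\mathbb B$, and a call returns a fixed cut $c_{i,y}$ whose slope has norm at most $1$. We fix a minimizer $\lambda^\star$. Only oracle calls are counted.

## 3 Local models of the dual function

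### 3.1 Residuals and the sampled body

The method keeps affine minorants $\ell_i\le g_i$ with slopes of norm at most $1$. Their *residuals* $D_i:=g_i-\ell_i$ are nonnegative, convex and $2$-Lipschitz. It also keeps a number $\Delta\in[\epsilon,2N]$ such that

$$
\sum_iD_i(\lambda^\star)\le\Delta.\tag{4}
$$

Draw a list $R$ of $\lceil N^{1/5}\rceil$ independent uniform indices, and define

$$
\tau:=\Delta N^{-3/4},\qquad W:=\{\lambda\in\mathbb B:\ D_i(\lambda)\le\tau\ \text{ for all }i\in R\}.\tag{5}
$$

A membership query to $W$ costs $|R|$ calls.

**Lemma 3.1.** *Under (4), with probability at least $1-5N^{-1/20}$:*

*(a) $D_i(\lambda^\star)\le\tau/2$ for every $i\in R$;*

*(b) at every $\lambda\in W$, at most $\mathcal O(nLN^{4/5})$ indices satisfy $D_i(\lambda)>2\tau$.*

### 3.2 The entropic barrier

Let $Z(\theta):=\log\int_We^{\langle\theta,\lambda\rangle}d\lambda$, and let $\pi_\theta$ be the distribution on $W$ with density $e^{\langle\theta,\lambda\rangle-Z(\theta)}$. Its mean and covariance are $m(\theta)=\nabla Z(\theta)$ and $\Sigma(\theta)=\nabla^2Z(\theta)$. The conjugate $Z^*$ is the entropic barrier of $W$, and its Dikin ellipsoids are

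$$
E_\theta(r):=\{\lambda:\|\lambda-m(\theta)\|_{\Sigma(\theta)^{-1}}\le r\}.
$$

We use four known facts.

**(F1)** Both $Z$ and $Z^*$ are self-concordant [12]. For $\varphi\in\{Z,Z^*\}$, $H=\nabla^2\varphi(u)$ and $s=\|v-u\|_H$, this gives $\langle\nabla\varphi(v)-\nabla\varphi(u),v-u\rangle\ge s^2/(1+s)$. If $s<1$, it also gives [19, §4.1]

$$
(1-s)^2H\preceq\nabla^2\varphi(v)\preceq(1-s)^{-2}H,\qquad
\|\nabla\varphi(v)-\nabla\varphi(u)-H(v-u)\|_{H^{-1}}\le\frac{s^2}{1-s}.
$$

**(F2)** For every $\theta$, $\|\theta\|^2_{\Sigma(\theta)}\le n$ [13]. Integrating $\frac{d}{ds}\langle\theta,m(s\theta)\rangle\le n/s^2$ over $s\ge1$ yields $\langle\theta,\lambda-m(\theta)\rangle\le n$ for all $\lambda\in W$.

**(F3)** Given a ball of radius $\rho$ inside $W\subseteq\mathbb B$, one can sample $\pi_\theta$ to total variation error $\xi$ with a number of membership queries polynomial in $n$, $\log(1/\rho)$, $\log(2+\|\theta\|)$ and $1/\xi$ [14, 20].

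**(F4)** A real log-concave random variable $Y$ with mean $0$ and variance $1$ has density at most $1$, and $\Pr(Y\ge0)\ge1/e$ [21, §5].

### 3.3 Screening the blocks

Draw $\lceil12\log N\rceil$ independent points from $\pi_\theta$ and make a pass at each. Let $S$ be the set of indices whose residual exceeds $2\tau$ at one or more of these points. For an affine function $a$, define the Euclidean norm $\|a\|_\theta^2:=a(m(\theta))^2+\|\nabla a\|^2_{\Sigma(\theta)}$.

**Lemma 3.2.** *With probability at least $1-N^{-2}$,*

$$
\|c_{i,y}-\ell_i\|_\theta\le41\tau\qquad\text{for all }i\notin S\text{ and all }y\in E_\theta(1/20).
$$

By Lemma 3.1(b), $|S|\le\mathrm{poly}\cdot N^{4/5}$. We can thus estimate the full cut $c_y:=\sum_ic_{i,y}$ without a pass. For each $y$, draw a fresh list $R'$ of $\lceil N^{4/5}\rceil$ independent uniform indices and set

$$
\tilde c_y:=\sum_{i\in S}c_{i,y}+\sum_{i\notin S}\ell_i+\frac N{|R'|}\sum_{i\in R',\ i\notin S}(c_{i,y}-\ell_i).\tag{6}
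$$

This estimate is unbiased. On the event of Lemma 3.2, for $y\in E_\theta(1/20)$,

$$
\big(\mathbb E\|\tilde c_y-c_y\|_\theta^2\big)^{1/2}\le41\tau N^{3/5}=41\Delta N^{-3/20}.\tag{7}
$$

### 3.4 The proximal step for the dual problem

Local problems are solved by the following inexact version of the accuracy certificates of [5].

**Lemma 3.3.** *Let $E\subset\mathbb R^n$ be an ellipsoid, $\Phi$ a convex function on $E$, and $q$ a known convex quadratic. Suppose that a query at $y\in E$ returns an affine function $\tilde a_y$ that is within $\eta$, on $E$, of a cut $a_y$ of $\Phi$ at $y$. Suppose also that $|\langle\nabla\tilde a_y+\nabla q(y),\lambda-\lambda'\rangle|\le V$ for $\lambda,\lambda'\in E$. Then $\mathcal O(n^2\log(2+V/\eta))$ queries $y_j$ suffice to find $\lambda^+\in E$ and convex weights $\alpha_j$ with*

$$
\sum_j\alpha_ja_{y_j}(\lambda)+q(\lambda)\ \ge\ \Phi(\lambda^+)+q(\lambda^+)-3\eta\qquad\text{for all }\lambda\in E.\tag{8}
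$$

## 4 Primal-dual decomposition methods

### 4.1 The dual path-following algorithm

Fix a sufficiently small absolute constant $\delta$, and then a sufficiently large absolute constant $\kappa$. If $N<(nL)^\kappa$, the ellipsoid method solves (3) with $(nL)^{\mathcal O(1)}$ calls. Otherwise we use Algorithm 1.

---

**Algorithm 1** (*Screened dual path-following*)

**Initialization:** Set $\ell_i=c_{i,0}$ for all $i$, and $\Delta=2N$.

**While** $\Delta>\epsilon$, perform a *stage*:

1. Form $W$ by (5). Set $\theta=0$ and $t=\delta/N$.
2. Repeat the following *round*:
   - 2.a. By sampling, find $\hat m,\hat\Sigma$ with $\|\hat m-m(\theta)\|_{\Sigma(\theta)^{-1}}\le\delta^2$ and $(1-\delta)\Sigma(\theta)\preceq\hat\Sigma\preceq(1+\delta)\Sigma(\theta)$.
   - 2.b. Screen the blocks as in Section 3.3, obtaining $S$.
   - 2.c. Put $q(\lambda)=\langle\theta,\lambda-\hat m\rangle+\frac12\|\lambda-\hat m\|^2_{\hat\Sigma^{-1}}$ and $E=\{\lambda:\|\lambda-\hat m\|_{\hat\Sigma^{-1}}\le1/25\}$. Apply Lemma 3.3 with $\Phi=tG$, $\tilde a_y=t\tilde c_y$ and $\eta=\delta^4$, obtaining $\lambda^+$ and $(y_j,\alpha_j)_j$.
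   - 2.d. If $t\ge4nN^{1/20}/\Delta$, go to Step 3. Otherwise set $\theta\leftarrow\nabla q(\lambda^+)$ and $t\leftarrow(1+\delta/(4\sqrt n))t$.
3. For $i\in S$, set $\ell_i\leftarrow\sum_j\alpha_jc_{i,y_j}$. For each $i\notin S$, independently draw $j(i)\sim\alpha$ and set $\ell_i\leftarrow c_{i,y_{j(i)}}$.
4. Set $\Delta\leftarrow\Delta N^{-1/20}$.

**Output:** The last $\lambda^+$.

---

*Complexity per iteration:* Step 2.b costs $\mathcal O(\log N)$ passes. Steps 2.a and 2.c together cost $\mathrm{poly}\cdot N^{4/5}$ calls, which is at most one pass. Step 3 costs at most one pass.

**Theorem 4.1.** *With probability at least $0.9$, the method finds $\lambda\in\mathbb B$ with $G(\lambda)\le G^\star+\epsilon$, using*

$$
\mathcal O(N\sqrt n\,L^2)+(nL)^{\mathcal O(1)}\tag{9}
$$

*calls to the individual functions $g_i$.*

*The worst-case analytical complexity:* There are $\mathcal O(L/\log N)$ stages, each has $\mathcal O(\sqrt nL)$ rounds, and each round makes $\mathcal O(\log N)$ passes. Their product gives the first term of (9).

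The theorem also covers a feasible problem $\min\{h_0(\lambda):\lambda\in\mathbb B,\ h_i(\lambda)\le0,\ 1\le i\le N\}$ with black-box convex $1$-Lipschitz data. Minimizing $h_0+(3/\epsilon)\sum_i\max\{h_i,0\}$ to accuracy $\epsilon$ makes both the objective excess and the total violation at most $\epsilon$. After rescaling, the cost is again (9).

### 4.2 Primal recovery

An accurate price does not determine a nearly feasible primal point, because blocks at a kink must mix several responses. A small random shift of each block's price leaves few such blocks, and screening finds them. Set

$$
\mu=\frac{\epsilon^2}{6N},\qquad \sigma=\frac{\epsilon}{4N\sqrt n},\qquad \zeta=\frac{2nN^2s^2}{\sigma},\qquad \rho=\frac s{40n},
$$

where $s$ is the largest number in $(0,1]$ such that

$$
N\zeta+\frac{(N\zeta/\rho)^2}{2\mu}\le\frac\epsilon4.\tag{10}
$$

The logarithms of all these parameters are $\mathcal O(L)$ in absolute value.

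---

**Algorithm 2** (*Screened primal-dual decomposition*)

1. Draw independent $w_i$ uniformly from $[-\sigma,\sigma]^n$. Put $\hat g_i(\lambda)=g_i(\lambda+w_i)$ and $\hat G=\sum_i\hat g_i+\frac\mu2\|\cdot\|^2$.
2. Using Theorem 4.1 after rescaling, minimize $\hat G$ over $(N/\mu)\mathbb B$ to accuracy $\mu\rho^2/2$. Call the result $\hat\lambda$.
3. Compute the cut $\ell_i$ of each $\hat g_i$ at $\hat\lambda$. Make passes at $20L$ independent uniform points of $\hat\lambda+[-s/n,s/n]^n$. Let $S$ contain the indices with $\hat g_i-\ell_i>\zeta$ at some tested point.
4. Apply Lemma 3.3, with exact cuts, to $\Phi=\sum_{i\in S}\hat g_i+\sum_{i\notin S}\ell_i$, $q=\frac\mu2\|\cdot\|^2$, $E=(N/\mu)\mathbb B$ and $\eta=\epsilon/12$.

**Output:** $\bar x_i=\sum_j\alpha_jx_i^*(y_j+w_i)$ for $i\in S$, and $\bar x_i=x_i^*(\hat\lambda+w_i)$ for $i\notin S$.

---

**Theorem 4.2.** *Under Assumption A.1, with probability at least $0.8$, Algorithm 2 returns an $\epsilon$-solution of (1) within the number of block calls in (9). All but $\mathcal O(nL)$ of the blocks $\bar x_i$ are single outputs of their sharp operators.*

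## 5 Optimality

**Theorem 5.1.** *There are absolute constants $c,C>0$ such that the following holds whenever $n\ge C\log N$, $N\ge\sqrt n$ and $\epsilon\le1/(32n)$. Every randomized algorithm that finds an $\epsilon$-solution of (1) with probability at least $1/2$, on every instance satisfying Assumption A.1, needs at least*

$$
c\,N\sqrt{n/\log N}
$$

*block calls in the worst case. This remains true when every $f_i$ is $1/(16n^2)$-strongly convex. The same bound holds for (3), even when every $\nabla g_i$ is $4n^2$-Lipschitz.*

No restriction is placed on the queries or on how the output is formed. For $N\ge(nL)^{\kappa'}$, with $\kappa'$ an absolute constant, the upper and lower bounds differ by a factor $\mathcal O(L^{5/2})$. Since the hard duals are smooth, no Hölder order $\nu\in[0,1]$ improves the high-accuracy complexity.

## 6 Conclusions

With many blocks, sharp operators alone give the $\widetilde{\mathcal O}(\sqrt n)$ pass count associated with interior-point methods, and this count is optimal up to logarithmic factors. The same holds for general convex finite sums. We have not determined the exact power of $L$, or the complexity when $N$ is a small power of $n$. In that range the additive term in (9) dominates and cutting planes remain preferable.

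---

# Supplementary document

Section A proves the lemmas of Section 3. Sections B, C and D prove Theorems 4.1, 4.2 and 5.1.

## A The key estimates of the local model

**Proof of Lemma 3.1.** By (4), at most $2\Delta/\tau=2N^{3/4}$ indices have $D_i(\lambda^\star)>\tau/2$. The probability that $R$ contains one is at most $4N^{-1/20}$. This proves (a).

For (b), take a $\tau/8$-net of $\mathbb B$ with $e^{\mathcal O(nL)}$ points. Suppose that more than $pN$ residuals exceed $3\tau/2$ at a given net point. Then $R$ misses all of them with probability at most $e^{-p|R|}$. With $p=\mathcal O(nL/|R|)$, the union of these events over the net has probability at most $1/N$.

Outside this union, let $\lambda$ have more than $pN$ residuals above $2\tau$. They all exceed $7\tau/4$ at the nearest net point. Hence some $i\in R$ has residual above $3\tau/2$ there, and $D_i(\lambda)>\tau$. So $\lambda\notin W$. ∎

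**Lemma A.1.** *Let $\pi$ be log-concave with mean $m$ and covariance $\Sigma\succ0$. Every closed convex set $Q$ with $\pi(Q)>3/4$ contains $\{\lambda:\|\lambda-m\|_{\Sigma^{-1}}\le1/10\}$.*

*Proof.* We may take $m=0$ and $\Sigma=I$. If $Q$ omits a point of norm at most $1/10$, then $Q\subseteq\{\lambda:\langle u,\lambda\rangle\le1/10\}$ for some unit vector $u$. The marginal of $\pi$ along $u$ is log-concave. By (F4), the complement of this half-space has measure at least $1/e-1/10>1/4$, a contradiction. ∎

**Proof of Lemma 3.2.** Let $Q_i=\{\lambda\in W:D_i(\lambda)\le2\tau\}$. An index with $\pi_\theta(Q_i)\le3/4$ escapes $S$ with probability at most $(3/4)^{12\log N}\le N^{-3}$. By Lemma A.1, with probability at least $1-N^{-2}$, every $i\notin S$ satisfies $D_i\le2\tau$ on $E_\theta(1/10)$.

For such an $i$ and $y\in E_\theta(1/20)$, put $a=c_{i,y}-\ell_i$. Then $0\le a(y)\le2\tau$, and $a\le D_i\le2\tau$ within local distance $1/20$ of $y$. Hence $\|\nabla a\|_{\Sigma(\theta)}\le40\tau$. It follows that $-2\tau\le a(m(\theta))\le2\tau$, and so $\|a\|_\theta\le41\tau$. ∎

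**Proof of Lemma 3.3.** We may assume $V\ge\eta$. Run the central-cut ellipsoid method starting from $E$. If the center lies outside $E$, cut it with a hyperplane that keeps $E$. If it is a point $y_j\in E$, query it and cut with $d_j=\nabla\tilde a_{y_j}+\nabla q(y_j)$. Stop when $d_j=0$ or when the volume falls below $(\eta/V)^n\mathrm{vol}(E)$. This takes the stated number of steps.

For every $\lambda\in E$ there is a $j$ with $\langle d_j,\lambda-y_j\rangle\ge-\eta$. This is clear if some $d_j=0$. Otherwise, by the volume bound, some point $\lambda'$ of $\lambda+(\eta/V)(E-\lambda)\subseteq E$ was removed by a queried cut. For that cut, $\langle d_j,\lambda'-y_j\rangle\ge0$, which gives the claim.

Let $\lambda^+$ be the query minimizing $\tilde a_{y_j}(y_j)+q(y_j)$, and let $v$ be this minimum. By convexity of $q$, we have $\max_j\tilde a_{y_j}+q\ge v-\eta$ on $E$. The minimax theorem gives convex weights, depending only on known functions, with $\sum_j\alpha_j\tilde a_{y_j}+q\ge v-\eta$ on $E$. Replacing each $\tilde a_{y_j}$ by $a_{y_j}$, and $v$ by $(\Phi+q)(\lambda^+)$, loses at most $2\eta$. ∎

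## B Convergence analysis of the dual path-following algorithm

Assume $N\ge(nL)^\kappa$. Initially (4) holds, because $D_i(0)=0$ and $D_i$ is $2$-Lipschitz. Consider a stage that starts with (4). We first assume that:

- the conclusions of Lemmas 3.1 and 3.2 and the bounds of Step 2.a hold;
- every estimate used in Step 2.c satisfies $t\|\tilde c_y-c_y\|_\theta\le\delta^4/2$;
- the sum $\ell^+$ of the minorants produced in Step 3 satisfies $t\|\ell^+-\bar c\|_\theta\le\delta^4$, where $\bar c:=\sum_j\alpha_jc_{y_j}$.

Section B.3 bounds the probability that any of these fails. For small $\delta$ we have $E\subseteq E_\theta(1/20)$, so Lemma 3.3 applies in Step 2.c.

### B.1 Tracking the central path

Let $m_t$ be the minimizer of $tG+Z^*$. It lies in the interior of $W$. Put $\theta_t=\nabla Z^*(m_t)$, so that

$$
m_t=m(\theta_t),\qquad-\theta_t\in t\,\partial G(m_t).\tag{11}
$$

We show that every round starts with

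$$
\|\theta-\theta_t\|_{\Sigma(\theta_t)}\le\delta.\tag{12}
$$

In the first round, $\theta=0$, $\|\theta_t\|\le tN=\delta$ and $\Sigma(\theta_t)\preceq I$, so (12) holds.

*The Newton step.* Assume (12), and use linear coordinates in which $\Sigma(\theta_t)=I$. Write $|\cdot|$ for the Euclidean norm in these coordinates. By (F1) and Step 2.a,

$$
\hat m=m_t+(\theta-\theta_t)+\mathcal O(\delta^2),\qquad\hat\Sigma=I+\mathcal O(\delta),
$$

with errors in the Euclidean and spectral norms. Thus $E$ contains the ball of radius $\delta^2$ about $m_t$, and

$$
\nabla q(m_t)=\theta+\hat\Sigma^{-1}(m_t-\hat m)=\theta_t+\mathcal O(\delta^2).\tag{13}
$$

The function $P=tG+q$ is $\frac12$-strongly convex. By (11) and (13), it has a subgradient of norm $\mathcal O(\delta^2)$ at $m_t$. Evaluating (8) at $m_t$ and using $\bar c\le G$ gives $P(\lambda^+)\le P(m_t)+3\delta^4$. Consequently

$$
|\lambda^+-m_t|=\mathcal O(\delta^2),\qquad
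P(\lambda^+)=P(m_t)+\mathcal O(\delta^4),\qquad
\nabla q(\lambda^+)=\theta_t+\mathcal O(\delta^2).\tag{14}
$$

*The parameter update.* Let $t'=(1+\xi)t$ with $\xi=\delta/(4\sqrt n)$, and let $d=|m_{t'}-m_t|$. By (F1), monotonicity of $\partial G$ in (11), and (F2), in that order,

$$
\frac{d^2}{1+d}\le\langle\theta_{t'}-\theta_t,m_{t'}-m_t\rangle\le\xi\langle\theta_t,m_{t'}-m_t\rangle\le\frac{\delta d}4 .
$$

So $d\le\delta/3$, and (F1) gives $|\theta_{t'}-\theta_t|\le d/(1-d)\le\delta/2$. Together with (14), for small $\delta$,

$$
\|\nabla q(\lambda^+)-\theta_{t'}\|_{\Sigma(\theta_{t'})}\le\frac{\delta/2+\mathcal O(\delta^2)}{1-\delta/2}\le\delta .
$$

This is (12) for the next round.

### B.2 Progress of a stage

Consider the last round of the stage, in the same coordinates.

*The dual objective.* Lemma 3.1(a) gives $\lambda^\star\in W$. By (11) and (F2),

$$
t(G(m_t)-G^\star)\le\langle\theta_t,\lambda^\star-m_t\rangle\le n.
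$$

By (13), (14) and $|\theta_t|\le\sqrt n$,

$$
t(G(\lambda^+)-G(m_t))\le3\delta^4+q(m_t)-q(\lambda^+)=\mathcal O(\delta^2\sqrt n)\le n.
$$

Therefore

$$
G(\lambda^+)-G^\star\le2n/t\le\Delta N^{-1/20}.\tag{15}
$$

*The new minorants.* Let $Q=t\bar c+q$. By (8), (14) and $Q\le P$,

$$
Q(\lambda)\ge P(m_t)-\mathcal O(\delta^4)\ge Q(m_t)-\mathcal O(\delta^4)\qquad(\lambda\in E).
$$

Taking $\lambda=m_t$ gives $t\bar c(m_t)\ge tG(m_t)-\mathcal O(\delta^4)$. Taking a step of length $\delta^2$ from $m_t$ against $\nabla Q(m_t)$ gives $|\nabla Q(m_t)|=\mathcal O(\delta^2)$. By (13) and the assumed bound on $\ell^+-\bar c$,

$$
t\ell^+(m_t)\ge tG^\star-1,\qquad\theta':=-t\nabla\ell^+=\theta_t+\mathcal O(\delta^2).
$$

The point $\lambda^\star$ may be far from $m_t$ in the local norm, so we apply (F2) at $\theta'$ itself:

$$
t\big(\ell^+(m_t)-\ell^+(\lambda^\star)\big)
=\langle\theta',\lambda^\star-m(\theta')\rangle+\langle\theta',m(\theta')-m_t\rangle
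\le n+\mathcal O(\delta^2\sqrt n)\le2n.
$$

Hence $G^\star-\ell^+(\lambda^\star)\le3n/t\le\Delta N^{-1/20}$, which is (4) for the next stage. After the last stage, (15) gives the required accuracy.

### B.3 The worst-case complexity analysis

The total number of rounds is at most $\mathrm{poly}$. None of the polynomials below depends on $\kappa$.

*Sampling.* By Lemma 3.1(a), the ellipsoid method finds $\lambda_0\in\mathbb B$ with $\max_{i\in R}D_i(\lambda_0)\le5\tau/8$ in $\mathrm{poly}\cdot|R|$ calls. For $\rho_0=\min\{1,\tau\}/16$, the ball of radius $\rho_0$ about $(1-\rho_0)\lambda_0$ lies in $W$. This is the ball required in (F3).

A convex body lies in its centered covariance ellipsoid of radius $n+1$ [22], so $\Sigma(0)\succeq(\rho_0/(n+1))^2I$. Successive values of $\theta$ differ by $\mathcal O(\delta)$ in the local norm. Thus $\Sigma(\theta)$ shrinks by at most a factor $2$ per round, and (F2) gives $\log(2+\|\theta\|)\le\mathrm{poly}$.

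Standardized log-concave variables have bounded fourth moments. By Chebyshev's inequality, $\mathrm{poly}$ samples therefore achieve Step 2.a with any prescribed inverse-polynomial failure probability. By (F3), all samples in the run can be coupled with exact ones, at $\mathrm{poly}\cdot N^{1/5}$ calls each. We choose the polynomials so that these two sources of failure have total probability at most $0.01$.

*Local solves.* Throughout a stage, $t\le8nN^{1/20}/\Delta$. By (7),

$$
t^2\,\mathbb E\|\tilde c_y-c_y\|_\theta^2=\mathcal O(n^2N^{-1/5}).
$$

In Lemma 3.3 we may take $V=\mathcal O(tN+\sqrt n)$. Each round thus uses $\mathcal O(n^2L)$ estimates, each costing $|S|+|R'|\le\mathrm{poly}\cdot N^{4/5}$ calls.

*Minorant updates.* The choices in Step 3 are independent, and $\mathbb E\ell^+=\bar c$. By Lemma 3.2,

$$
t^2\,\mathbb E\|\ell^+-\bar c\|^2_\theta\le t^2N(41\tau)^2=\mathcal O(n^2N^{-2/5}).
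$$

Each of these bounds holds conditionally on the preceding successful steps. By Markov's inequality, Lemmas 3.1 and 3.2, and a union bound, the run fails with probability at most $0.01+\mathrm{poly}\cdot N^{-1/20}$. For large $\kappa$ this is at most $0.1$, and also $\mathrm{poly}\cdot N^{4/5}\le N$.

A successful run therefore makes $\mathcal O(L/\log N)\cdot\mathcal O(\sqrt nL)\cdot\mathcal O(\log N)$ passes. We abort any run that exceeds this budget. This proves Theorem 4.1. ∎

## C Analysis of the primal recovery

The function $\hat G$ is $\mu$-strongly convex, and its minimizer $\lambda_w$ over $\mathbb R^n$ lies in $(N/\mu)\mathbb B$. On that ball, $\hat G$ is a sum of $N$ convex $2$-Lipschitz functions. With probability at least $0.9$, Step 2 gives $\|\hat\lambda-\lambda_w\|\le\rho$ at cost (9).

### C.1 Few blocks are selected

Let $e_k$ be the coordinate vectors, and define

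$$
o_i(\lambda)=\sum_{k=1}^n\big[\hat g_i(\lambda+se_k)+\hat g_i(\lambda-se_k)-2\hat g_i(\lambda)\big]\ge0 .
$$

For any $1$-Lipschitz $\varphi:\mathbb R\to\mathbb R$, telescoping gives

$$
\int_{-\sigma}^{\sigma}[\varphi(u+s)+\varphi(u-s)-2\varphi(u)]\,du\le2s^2.
$$

For fixed $\lambda$, it follows that $\mathbb E\,o_i(\lambda)\le ns^2/\sigma$ and $\Pr(o_i(\lambda)>\zeta/2)\le N^{-2}$. These events are independent across $i$, so at least $j$ of them occur with probability at most $N^{-j}$.

Each $o_i$ is $4n$-Lipschitz. Take a $\zeta/(8n)$-net of $(N/\mu)\mathbb B$ of size $e^{\mathcal O(nL)}$. By a union bound, with probability at least $0.99$, every point of this ball has at most $\mathcal O(nL)$ indices with $o_i>\zeta$.

The function $\hat g_i-\ell_i$ is nonnegative and convex. At each point $\hat\lambda\pm se_k$ it is at most $o_i(\hat\lambda)$, and the convex hull of these points contains the test cube of Step 3. So $i\in S$ implies $o_i(\hat\lambda)>\zeta$, and $|S|=\mathcal O(nL)$. Steps 3 and 4 thus cost $\mathcal O(NL)+\mathrm{poly}$ calls.

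### C.2 The objective residual and the feasibility gap

The test distribution has covariance $s^2I/(3n^2)$. By Lemma A.1, with probability at least $1-N(3/4)^{20L}\ge0.99$, every $i\notin S$ satisfies $0\le\hat g_i-\ell_i\le\zeta$ on the ball of radius $2\rho$ about $\hat\lambda$. For such an $i$, every subgradient of $\hat g_i$ at $\lambda_w$ is within $\zeta/\rho$ of $\nabla\ell_i$.

Consequently, at $\lambda_w$, the function $\Phi+q$ of Step 4 has value at least $\hat G(\lambda_w)-N\zeta$ and a subgradient of norm at most $N\zeta/\rho$. Strong convexity, (10) and weak duality give

$$
\min(\Phi+q)\ge\hat G(\lambda_w)-\frac\epsilon4\ge-f^\star-N\sigma\sqrt n-\frac\epsilon4=-f^\star-\frac\epsilon2 .
$$

Each cut of $\hat g_i$ has the form $-\langle\lambda+w_i,A_ix\rangle-f_i(x)$. By convexity of $f_i$, the averaged cut in (8) is at most $-\langle\lambda,A\bar x\rangle-f(\bar x)+\epsilon/4$. Evaluating (8) at $\lambda=A\bar x/\mu\in E$ yields

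$$
f(\bar x)+\frac{\|A\bar x\|^2}{2\mu}\le f^\star+\epsilon .
$$

This bounds the objective. Since $f^\star-f(\bar x)\le2N$, it also gives $\|A\bar x\|^2\le6N\mu=\epsilon^2$. This proves Theorem 4.2. ∎

## D The lower bound

### D.1 The hard instances

Set

$$
\beta=\sqrt{20\log(nN)/n},\qquad k=\lfloor1/(2\beta)\rfloor,\qquad\gamma=1/n,\qquad\mu=\gamma/(8n).
$$

For large $C$, the hypotheses give $\beta\le1/8$, $4\le k\le\sqrt n/8\le N/8$, and $k=\Omega(\sqrt{n/\log N})$.

Draw a uniformly random orthonormal system $v_1,\dots,v_k$ and, independently, distinct uniformly random indices $i_1,\dots,i_{k+1}$. Define

$$
Y_t=\{y\in\mathbb B:\ |\langle v_j,y\rangle|\le\beta\ \text{ for all }j\le t\},
$$

and the affine functions

$$
h_1(\lambda)=(k+1)\gamma-\langle v_1,\lambda\rangle,\qquad
h_j(\lambda)=\langle v_{j-1}-v_j,\lambda\rangle-\gamma\quad(2\le j\le k),\qquad
h_{k+1}(\lambda)=\langle v_k,\lambda\rangle-\gamma .
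$$

Each block $i$ has a family $\mathcal A_i$ of affine functions. It consists of the zero function, the *wall functions* $2\beta\langle y,\cdot\rangle-\gamma$ for $y\in Y_k$, and also $h_j$ if $i=i_j$. Let $\psi_i$ be the maximum of this family, and let $\mathcal X_i$ be the convex hull of its slopes. Take $A_i=-I$, $b=0$, $\mathcal K=\{0\}$, and

$$
f_i(x)=\psi_i^*(x)+\frac\mu2\|x\|^2,\qquad
\psi_i^*(x)=\min\{-a(0):a\in\mathrm{conv}\,\mathcal A_i,\ \nabla a=x\}.
$$

At $\lambda$, the sharp operator returns the unique $x$ with $x\in\partial\psi_i(p)$ for $p=\lambda-\mu x$. The returned value is determined by $x$, $p$ and $\psi_i(p)$.

All slopes have norm at most $\sqrt2$, and $|f_i|\le1$. Halving every $A_i$ and $f_i$ gives Assumption A.1 and the strong convexity and smoothness constants of the theorem. It therefore suffices to treat the unscaled instance at accuracy $\gamma/16$.

The point $\lambda^\circ=\gamma\sum_{j=1}^k(k+2-j)v_j$ lies in $\mathbb B$. It satisfies $h_j(\lambda^\circ)=0$ for $j\le k$, and $h_{k+1}(\lambda^\circ)=\gamma$. Every wall function is nonpositive at $\lambda^\circ$, because $2\beta\langle y,\lambda^\circ\rangle\le4\beta^2k^2\gamma\le\gamma$ for $y\in Y_k$.

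### D.2 The directions are revealed one at a time

Fix the random bits of an algorithm that makes at most $T=\lfloor kN/50\rfloor$ calls. We compare its run with a simulation that keeps a counter $t$, initially $0$.

On a query to block $i$, the simulation first increments $t$ if $i=i_{t+1}$, and stops if $t=k$. Otherwise it answers as if $Y_k$ were $Y_t$ and only $h_1,\dots,h_t$ were present. Given the simulated history, each $v_j$ with $j>t$ is uniform on the unit sphere orthogonal to $v_1,\dots,v_t$.

When the counter reaches $t$, the index $i_{t+1}$ is uniform among the $N-t$ remaining indices. The next increment thus occurs within $N/10$ calls with probability at most $1/5$. Reaching $t=k$ within $T$ calls requires at least $4k/5$ such short phases. By Markov's inequality, this has probability at most $1/4$.

For a vector $z$ determined by the simulated history, let $z_\perp$ be its component orthogonal to $v_1,\dots,v_t$. Call $z$ *regular* if

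$$
|\langle v_j,z\rangle|\le\beta\|z_\perp\|\qquad\text{for all }j>t.
$$

By the spherical cap bound, regularity fails with probability at most $2ke^{-n\beta^2/4}=2k(nN)^{-5}$.

Each simulated answer $x$ is the slope of a convex combination of functions that are active at $p=\lambda-\mu x$. Its wall functions can be merged into one, whose vector $y$ maximizes $\langle\cdot,p\rangle$ over $Y_t$. If no wall function is used, choose any maximizer $y$ as a function of the history.

Suppose that $p$ and $y$ are regular. Then $y\in Y_k$, so the true and simulated walls have the same value at $p$. Any omitted $h_j$ in the queried block has $j\ge t+2$, and hence

$$
h_j(p)\le2\beta\|p_\perp\|-\gamma\le2\beta\langle y,p\rangle-\gamma .
$$

The second inequality holds because $Y_t$ contains every unit vector orthogonal to $v_1,\dots,v_t$. The same combination is therefore active in the true $\psi_i$ at $p$, and the simulated answer equals the true answer.

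A union bound over at most $2T+N$ vectors gives the following event probability greater than $1/2$: the two runs coincide, they end with $t<k$, and all output vectors are regular. We show that the output is incorrect on this event.

### D.3 An accurate output reveals the last direction

*Problem (1).* We have $\sum_{j=1}^{k+1}h_j\equiv\gamma$. Taking $x_{i_j}=\nabla h_j$, with all other blocks zero, is therefore feasible. This gives $f^\star\le-\gamma+(k+1)\mu\le-7\gamma/8$.

Let $x$ be a $\gamma/16$-solution. Choose $a_i\in\mathrm{conv}\,\mathcal A_i$ with $\nabla a_i=x_i$ and $-a_i(0)=\psi_i^*(x_i)$. Then

$$
\sum_ia_i(\lambda^\circ)\ge-\Big\|\sum_ix_i\Big\|-f(x)\ge\frac{3\gamma}4 .
$$

Only $h_{k+1}$ is positive at $\lambda^\circ$, so it has weight at least $3/4$ in $a_{i_{k+1}}$. Hence $\langle v_k,x_{i_{k+1}}\rangle\ge3/4-2\beta\ge1/2$, while $\|x_{i_{k+1}}\|\le1$. This vector is not regular.

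*Problem (3).* Remove $h_{k+1}$ from the instance, which leaves Section D.2 valid. The dual components satisfy $\max\{0,\psi_i-\mu\}\le g_i\le\psi_i$, so $G^\star=G(\lambda^\circ)=0$. If $G(\lambda)\le\gamma/16$, then

$$
2\gamma-\langle v_k,\lambda\rangle=\sum_{j\le k}h_j(\lambda)\le\frac\gamma{16}+k\mu\le\frac\gamma4,
\qquad
2\beta\max_{y\in Y_k}\langle y,\lambda\rangle\le\frac{5\gamma}4 .
$$

The first inequality gives $\langle v_k,\lambda\rangle\ge7\gamma/4$. If $\lambda$ were regular, then $\lambda_\perp/\|\lambda_\perp\|$ would belong to $Y_k$. The second inequality would then give $\langle v_k,\lambda\rangle\le\beta\|\lambda_\perp\|\le5\gamma/8$, a contradiction.

In both problems, the algorithm fails with probability greater than $1/2$ on the random instance. Averaging over its random bits gives a fixed instance on which it does so. This proves Theorem 5.1. ∎
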